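\documentclass[12pt,a4paper]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{mainthm}{\sc Theorem}
\renewcommand\themainthm{\Alph{mainthm}}
\newtheorem{lem}{\sc Lemma}[section]
\newtheorem{prop}[lem]{\sc Proposition}

\title{Travelling solitary waves of the discrete nonlinear Schr\"odinger equation and homoclinic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the cubic discrete nonlinear Schr\"odinger equation on $\Z$ has travelling solitary waves. For every velocity $v$ with $v_1<|v|<2$, where $v_1=0.4344\ldots$ is explicit, there are infinitely many of them. They decay exponentially and consist of two distant humps, each of which cancels the radiation of the other. We also prove that a single small hump, close to the soliton of the continuum equation, cannot travel. This holds for all velocities in $(0,2)$ outside an explicit sequence tending to zero. The second result comes from a comparison principle for a convolution equation in Fourier space. The first one is obtained by viewing travelling waves as symmetric homoclinic orbits of a reversible flow on $\C^3$.
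\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\paragraph{Travelling solitary waves.} We consider the cubic discrete nonlinear Schr\"odinger equation
\begin{equation}
\label{e:dnls}
i\dot u_n+u_{n+1}-2u_n+u_{n-1}+|u_n|^2u_n=0,\qquad n\in\Z.
\end{equation}
A \textit{travelling solitary wave} of velocity $v\neq0$ is a non-zero solution of the form $u_n(t)=e^{i\Omega t}\Phi(n-vt)$, where $\Omega\in\R$ and $\Phi:\R\to\C$ tends to zero at $\pm\infty$. In the continuum, such waves are produced by Galilean invariance. The lattice has no such symmetry, and it is an old problem whether \eqref{e:dnls} has any travelling solitary wave; see \cite{defw93,amb02} for numerical studies. The question is posed in this form by Jenkinson and Weinstein \cite[Section 1]{jw16}, who trace it back to the work of Peyrard and Kruskal on kinks \cite{pk84}. They report numerical evidence for a negative answer: a moving hump radiates, slows down, and is eventually pinned.

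We show that the answer is positive, although the evidence is right about a single small hump.

\paragraph{The convolution equation.} By the symmetry $n\mapsto-n$ we may assume $v>0$. Let $v=2\sin\kappa$ with $\kappa\in(0,\frac{\pi}{2})$, and let $\e>0$. The function
\begin{equation}
\label{e:ansatz}
u_n(t)=\e\sqrt{\cos\kappa}\;e^{i\kappa n+i((2+\e^2)\cos\kappa-2)t}\,U\bigl(\e(n-vt)\bigr)
\end{equation}
solves \eqref{e:dnls} exactly when
\begin{equation}
\label{e:main}
M(D)U=|U|^2U,
\end{equation}
where $D=-i\frac{\mathrm{d}}{\mathrm{d}x}$ and
\[
M(D)U:=U+\frac{2\cos\kappa\;U-e^{i\kappa}U(\cdot+\e)-e^{-i\kappa}U(\cdot-\e)+2i\e\sin\kappa\;U'}{\e^2\cos\kappa}.
\]
This is the convolution operator with symbol
\[
M(k)=1+\e^{-2}p(\e k),\qquad p(\xi):=2(1-\cos\xi)+2\tan\kappa\,(\sin\xi-\xi).
\]
As $\e\to0$, equation \eqref{e:main} formally becomes $-U''+U=|U|^2U$, which has the soliton
\[
Q(x):=\sqrt2\,\mathrm{sech}\,x.
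\]
However, $M$ has real zeros of size $1/\e$, which correspond to linear waves in resonance with the soliton. Their number changes at the velocities $v_1>v_2>\dots\to0$ defined by
\[
v_j:=2\sin\kappa_j,\qquad \kappa_j+\cot\kappa_j=\bigl(j+\tfrac12\bigr)\pi,\qquad \kappa_j\in\bigl(0,\tfrac\pi2\bigr).
\]
For $v>v_1=0.4344\ldots$ there is just one real zero.

\paragraph{Existence of waves with two humps.} Our main result is the following.

\begin{mainthm}
\label{t:A}
For every $v\in(v_1,2)$, equation \eqref{e:dnls} has infinitely many travelling solitary waves of velocity $v$. More precisely, there are sequences $\e_j\to0$, $L_j\to+\infty$, $\vartheta_j\in\R$, and solutions $U_j$ of \eqref{e:main} with $\e=\e_j$, such that
\[
|U_j(x)|\leq C\bigl(e^{-|x|/2}+e^{-|x-2L_j|/2}\bigr),\qquad
\bigl\|U_j-Q-e^{i\vartheta_j}Q(\cdot-2L_j)\bigr\|_\infty\to0.
\]
\end{mainthm}

The corresponding waves \eqref{e:ansatz} have $\ell^2$-norm $O(\sqrt{\e_j})$, so there are arbitrarily small ones. The substitution $u_n\mapsto(-1)^ne^{-4it}\overline{u}_n$ turns them into travelling solitary waves of the defocusing equation.

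\paragraph{Non-existence of waves with one hump.} The second theorem, which enters the proof of the first, says that the soliton itself does not survive on the lattice.

\begin{mainthm}
\label{t:B}
Let $v\in(0,2)\setminus\{v_1,v_2,\dots\}$. There are $\delta>0$ and $\e_0>0$ such that for $\e\in(0,\e_0)$ equation \eqref{e:main} has no solution $U$ with $\|U-Q\|_2+\|U-Q\|_\infty\leq\delta$.
\end{mainthm}

\paragraph{Earlier work.} Both statements have formal or numerical precedents. Oxtoby and Barashenkov \cite{ob07} computed the exponentially small radiation of a moving soliton by matched asymptotics, and their conclusion for the cubic equation agrees with Theorem \ref{t:B}. The closest work to Theorem \ref{t:A} is that of Pelinovsky and Rothos \cite{pr05}. Near $v=2$ they derived a Schr\"odinger equation with third order dispersion as a truncated normal form, and found families of two-hump waves of that truncation. A formal theory of such bound states is due to Calvo and Akylas \cite{ca97}. On the rigorous side, Bernier and Faou \cite{bf19} constructed approximate travelling waves which persist for long times. To our knowledge, neither theorem was previously proven for \eqref{e:dnls} at any velocity.

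\paragraph{Travelling waves as homoclinic orbits.} Our approach follows the treatment of the convolution equation for Gibbs measures on trees by Abbondandolo and Majer \cite{am26}. They regard its decaying solutions as homoclinic orbits of a reversible system. They then obtain symmetric solutions from the intermediate value theorem, by making an invariant manifold meet the fixed set of a reversing involution, a device which goes back at least to \cite{dev76}. They also superimpose distant solutions, and use the monotonicity of equations with positive coefficients.

In our problem the equilibrium is a saddle-centre, and its unstable manifold is one dimension short of meeting the fixed set. The parameter $\e$ supplies this dimension. After one hump, the unstable orbit comes back close to the equilibrium, and it is symmetric if a certain phase is a multiple of $2\pi$. Reversibility and the conservation of mass flux show that this phase diverges as $\e\to0$. The same mechanism produces the cascades of homoclinic orbits of Mielke, Holmes and O'Reilly \cite{mho92}, and the two-round orbits of \cite{bgg23}. The former start from a given homoclinic loop and the latter from an asymptotic formula for the splitting; we need neither. The reduction to a finite-dimensional flow is an elementary version of the centre manifold theorems of \cite{ik00,fs18}.

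Monotonicity is behind Theorem \ref{t:B}. Below the first resonance, the Fourier transform of \eqref{e:main} is a convolution equation with positive coefficients. We trap its solution between two explicit barriers, which are precise enough to detect an exponentially small term. Working in Fourier space is in the spirit of the formal method of \cite{ay95}, and positivity was used to prove the non-vanishing of a splitting constant in \cite{sur94}.

We do not know whether travelling solitary waves exist for $|v|\leq v_1$ or $|v|\geq2$, and we do not study their stability.

\numberwithin{equation}{section}

\section{The symbol and its inverse}
\label{s:symbol}

From now on $v\in(0,2)\setminus\{v_1,v_2,\dots\}$ is fixed and $\e$ is small. Unless otherwise stated, constants $C$ depend only on $v$. We write $\hat g(k)=\int g(x)e^{-ikx}\di x$ and $g^*(x)=\overline{g(-x)}$.

We have
\[
p(\xi)=\xi^2-\alpha\xi^3+O(\xi^4),\quad \alpha:=\tfrac13\tan\kappa,\qquad p'(\xi)=\frac{2(\sin(\kappa+\xi)-\sin\kappa)}{\cos\kappa}.
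\]
The local minima of $p$ are at $2\pi j$, with values $-4\pi j\tan\kappa$. The local maxima are at $(2j+1)\pi-2\kappa$, with values $4\tan\kappa\,(\kappa+\cot\kappa-(j+\frac12)\pi)$. The function $\kappa+\cot\kappa$ decreases from $+\infty$ to $\frac\pi2$ on $(0,\frac\pi2)$. Hence the non-zero real zeros $\xi_1<\dots<\xi_m$ of $p$ are positive and simple, $p>0$ on $(-\infty,\xi_1)\setminus\{0\}$, and $p'(\xi_1)<0$. If $v>v_1$, then $m=1$.

\begin{lem}
\label{l:fractions}
There is $\sigma>0$ such that the zeros of $M$ in the strip $|\im k|\leq2\sigma/\e$ are simple, and consist of $-i\lambda$, $i\bar\lambda$ and real numbers $k_1<\dots<k_m$, where $\lambda=1+O(\e)$ and $\e k_j=\xi_j+O(\e^2)$. Set
\[
\mu:=M'(-i\lambda)=-2i+O(\e),\qquad \beta:=i/\mu=-\tfrac12+O(\e),\qquad r_j:=1/p'(\e k_j).
\]
Then
\begin{equation}
\label{e:fractions}
\frac1{M(k)}=\frac{\beta}{ik-\lambda}-\frac{\bar\beta}{ik+\bar\lambda}+\sum_{j=1}^m\frac{\e r_j}{k-k_j}+\hat R(k),
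\end{equation}
where $R=R^*$ and $\int|R(x)|e^{\sigma|x|/\e}\di x\leq C\e^2$. For fixed $\eta>0$, the kernel $R$ depends continuously on small $\e>0$ in $L^1(e^{\eta|x|}\mathrm{d}x)$.
\end{lem}

\begin{proof}
In horizontal strips $p(\xi)=-2\xi\tan\kappa+O(1)$. So we can choose $\sigma$ such that all zeros of $p$ with $|\im\xi|\leq2\sigma$ are real. By Rouch\'e's theorem and the implicit function theorem, the zeros of $p+\e^2$ in this strip are a conjugate pair $\mp i\e+O(\e^2)$ and real numbers $\xi_j+O(\e^2)$. This gives the first assertions.

Surround $0,\xi_1,\dots,\xi_m$ by circles of a small fixed radius $r$. Outside them, $|p+\e^2|\geq(1+|\xi|)/C$ in the strip. The sum of the principal parts of $1/(p+\e^2)$ is a Cauchy integral over these circles, so it is bounded by $C/(1+|\xi|)$ outside the concentric discs of radius $2r$. After subtracting it from $1/(p+\e^2)$ we get a holomorphic function, which by the maximum principle is bounded by $C/(1+|\xi|)$ on the whole strip. It is real on $\R$. By the Paley--Wiener theorem, it is the Fourier transform of a function $R^0=(R^0)^*$ with $\|e^{2\sigma|x|}R^0\|_2\leq C$. Now \eqref{e:fractions} and the bound hold with $R(x):=\e R^0(x/\e)$. By dominated convergence, $\hat R$ depends continuously on $\e$ in $L^2$ of the lines $\im k=\pm2\eta$, which gives the last assertion.
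\end{proof}

\begin{lem}
\label{l:bounds}
Set $K:=k_1-1$. There are constants $C$ and $C_1$ such that:
\begin{enumerate}
\item[(i)] for real $k$ with $|k|\leq K$,
\[
\frac1C\leq\frac{1+k^2}{M(k)}\leq\frac{Ck_1}{k_1-|k|}\leq C(1+|k|);
\]
\item[(ii)] $|M(z)|\geq(C\e)^{-1}\min_j|z-k_j|$ if $|\re z|\geq k_1/2$ and $|\im z|\leq1$;
\item[(iii)] $|M(k+i\tau)|\geq M(k)-C_1\tau^2$ for $k\in\R$ and $\tau\in[-1,1]$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $p(\xi)/\xi^2$ is continuous and positive on $(-\infty,\xi_1)$, and near $k_j$ we have $M(z)=\e^{-2}(p(\e z)-p(\e k_j))$ with $p'(\xi_j)\neq0$. This gives (i) and, together with the linear growth of $p$, (ii). Statement (iii) follows from Taylor's formula for $\re M(k+i\tau)$, because $M'(k)$ is real and $M''(z)=p''(\e z)$ is bounded.
\end{proof}

\section{Non-existence of waves with one hump}
\label{s:nonex}

In this section we prove Theorem \ref{t:B}, assuming a proposition about barriers which is proven in the next section. We first show that a solution near $Q$ would be symmetric and $O(\e)$-close to $Q$. Set $\|V\|_*:=\sup_x e^{|x|/2}|V(x)|$.

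\begin{lem}
\label{l:apriori}
Let $\delta$ and $\e$ be small, and let $U$ solve \eqref{e:main} with $\|U-Q\|_2+\|U-Q\|_\infty\leq\delta$. After a translation and a rotation of the phase, $U=U^*$ and $\|U-Q\|_*\leq C\e$.
\end{lem}

\begin{proof}
Replace $U$ by a rotated translate which minimizes the $L^2$-distance from $Q$. This only multiplies $\delta$ by a constant, and $V:=U-Q$ then satisfies
\begin{equation}
\label{e:orth}
\re\int VQ'\di x=\im\int VQ\di x=0.
\end{equation}
Let $n:=|U|^2U\in L^1$. Since $\hat n$ is continuous and $\hat n/M=\hat U\in L^2$, we have $\hat n(k_j)=0$. Therefore
\[
z_j(x):=i\e r_j\int_{-\infty}^xe^{ik_j(x-s)}n(s)\di s=-i\e r_j\int_x^{+\infty}e^{ik_j(x-s)}n(s)\di s
\]
tends to zero at $\pm\infty$. It solves $(D-k_j)z_j=\e r_jn$. Set
\[
G(x):=-\beta e^{\lambda x}\mathbf{1}_{x<0}-\bar\beta e^{-\bar\lambda x}\mathbf{1}_{x>0}+R(x).
\]
By \eqref{e:fractions}, the bounded function $U-G*n-\sum z_j$ has Fourier transform supported in $\{k_1,\dots,k_m\}$, so it is a trigonometric polynomial. It is also the sum of an $L^2$ function and a function tending to zero, so it vanishes. We use the first formula for $z_j$ when $x<0$ and the second one when $x\geq0$, and obtain
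\begin{equation}
\label{e:integral}
U=G*n+\sum_jz_j=G_0*n+\mathcal{E}n,\qquad G_0(x):=\tfrac12e^{-|x|}.
\end{equation}
Here $\mathcal{E}$ is a linear operator, independent of $U$, whose norm with respect to $\|\cdot\|_*$ is $O(\e)$.

For $t\geq1$ let $s_t:=\sup_x\min\{e^{|x|/2},t\}|U(x)|<\infty$. We insert the bound $|n|\leq CQ^2+2|V|^2|U|$ into \eqref{e:integral}, using $\|V\|_\infty$ in the convolution and $\|V\|_2$ in the terms $z_j$. This gives $s_t\leq C+C\delta^2s_t$. Hence $\|U\|_*\leq C$.

The real linear operator $\mathcal{L}W:=W-G_0*(2Q^2W+Q^2\overline W)$ is a compact perturbation of the identity for the norm $\|\cdot\|_*$. The real and imaginary parts of an element of its kernel are decaying solutions of $-y''+y=3Q^2y$ and $-y''+y=Q^2y$. By the constancy of Wronskians, the kernel is spanned by $Q'$ and $iQ$. Thus $\|W\|_*\leq C\|\mathcal{L}W\|_*$ whenever $W$ satisfies \eqref{e:orth}. Since $Q=G_0*Q^3$, identity \eqref{e:integral} yields $\|V\|_*\leq C\delta\|V\|_*+C\e$, and so $\|V\|_*\leq C\e$.

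Finally, $U^*$ satisfies the same assumptions as $U$, including \eqref{e:orth}. Subtracting the two identities \eqref{e:integral}, we find $\|U-U^*\|_*\leq C\e\|U-U^*\|_*$. Hence $U=U^*$.
\end{proof}

If $U=U^*$, the function $f:=\hat U/2\pi$ is real and \eqref{e:main} becomes
\begin{equation}
\label{e:fourier}
Mf=\cN(f),\qquad \cN(f)(k):=\iint f(q_1)f(q_2)f(-q_3)\di q_1\di q_2,\quad q_3:=k-q_1-q_2.
\end{equation}
The map $\cN$ is monotone on nonnegative functions. The soliton $Q$ corresponds to
\[
f_0(k):=2^{-1/2}\,\mathrm{sech}(\pi k/2),\qquad (1+k^2)f_0=\cN(f_0).
\]
Set $\omega(k):=(1+k^2)/M(k)$ for $|k|\leq K$ and $\omega(k):=0$ otherwise. Given $B>0$, we define the barriers
\[
f_\pm:=f_0\,\omega\,e^{\psi_\pm},\qquad \psi_\pm(k):=\tfrac\alpha2\e k\pm B\bigl(\e\varphi(k)+\e^2k^2\bigr),\qquad \varphi(k):=\max\{1,|k|-\sqrt{|k|}\}.
\]
On $[-K,K]$ the functions $\psi_\pm$ are bounded by a constant depending on $B$ but not on $\e$.

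\begin{prop}
\label{p:barriers}
There is $K_0\geq1$ with the following property. If $B$ is large enough, and $\e$ is small enough in terms of $B$, then
\[
\cN(f_+)\leq(1-C_1\e)Mf_+\quad\mbox{and}\quad \cN(f_-)\geq Mf_-\qquad\mbox{for }K_0\leq|k|\leq K.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:B}]
Suppose that $U$ is a solution, normalized as in Lemma \ref{l:apriori}. Then $f$ is holomorphic for $|\im z|<\frac12$, and $f-f_0=O(\e)$ uniformly for $|\im z|\leq\frac14$. Set
\[
F(k):=\max_{|\tau|\leq\sqrt\e}|f(k+i\tau)|,\qquad T:=\sup_{|k|\geq K}F(k).
\]
We shall derive incompatible lower and upper bounds for $T$. Taking the Fourier transform of $(e^{\tau x}U)U\overline U$, we get
\begin{equation}
\label{e:shifted}
|(Mf)(k+i\tau)|\leq\cN(F)(k)\qquad\forall k\in\R,\ |\tau|\leq\sqrt\e.
\end{equation}

\medskip
\noindent\textit{Step 1: choice of the constants.} The function $F$ is uniformly bounded. The function $\max_{|\tau|\leq\sqrt\e}|(Mf)(\cdot+i\tau)|$ is uniformly bounded in $L^2$, by Plancherel's theorem applied to $Mf$ and to its derivative. Moreover, Lemma \ref{l:bounds} shows that $\max_{|\tau|\leq\sqrt\e}|M(\cdot+i\tau)|^{-1}$ is uniformly bounded in $L^2$ outside the intervals $|k-k_j|\leq1$. Hence $\|F\|_1\leq C$. For fixed $B$ we have $\|f_\pm\|_1\to\|f_0\|_1$ as $\e\to0$, by Lemma \ref{l:bounds} (i) and dominated convergence. So $\|F\|_1+\|f_+\|_1+\|f_-\|_1\leq C_2$ for small $\e$, with $C_2$ independent of $B$. Setting $C_3:=3C_2^2$, we have
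\begin{equation}
\label{e:lip}
\|\cN(g_1)-\cN(g_2)\|_\infty\leq C_3\|g_1-g_2\|_\infty\qquad\mbox{if }\|g_1\|_1,\|g_2\|_1\leq C_2.
\end{equation}
By Lemma \ref{l:bounds} (i), we can fix $K_1\geq K_0$ such that $M\geq2C_3+1$ for $K_1\leq|k|\leq K$.

For $|k|\leq K_1$ we have $f=f_0(1+O(\e))$. Since $f(k+i\tau)=f(k)+i\tau f'(k)+O(\tau^2)$ and $f'(k)$ is real, also $F=f_0(1+O(\e))$ there. As $\varphi\geq1$, we can fix $B$ so large that, for small $\e$, Proposition \ref{p:barriers} applies and
\begin{equation}
\label{e:low}
f_-\leq f\leq F\leq f_+\qquad\mbox{on }[-K_1,K_1].
\end{equation}

\medskip
\noindent\textit{Step 2: comparison.} We claim that
\begin{equation}
\label{e:trapped}
F\leq f_++T\quad\mbox{and}\quad f\geq f_--T\qquad\mbox{on }\R.
\end{equation}
Let $E:=\sup\max\{F-f_+,0\}$. Applying \eqref{e:lip} to $F$ and $\min\{F,f_+\}$, we get
\begin{equation}
\label{e:upper}
\cN(F)\leq\cN(f_+)+C_3E.
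\end{equation}
For $K_1\leq|k|\leq K$, Lemma \ref{l:bounds} (iii), \eqref{e:shifted} and Proposition \ref{p:barriers} give
\[
(M-C_1\e)F\leq\cN(F)\leq(M-C_1\e)f_++C_3E,
\]
so $F-f_+\leq E/2$ there. By \eqref{e:low} and the definition of $T$ we get $E\leq\max\{E/2,T\}$, that is, $E\leq T$.

Similarly, let $E':=\sup\max\{f_--f,0\}$. Applying \eqref{e:lip} to $f$ and $\max\{f,f_-\}$, we get
\begin{equation}
\label{e:lower}
Mf=\cN(f)\geq\cN(f_-)-C_3E'.
\end{equation}
Thus $f_--f\leq E'/2$ for $K_1\leq|k|\leq K$, and $E'\leq T$. This proves \eqref{e:trapped}.

\medskip
\noindent\textit{Step 3: a lower bound for $T$.} At $k=k_1$ the left-hand side of \eqref{e:lower} vanishes. In the integral $\cN(f_-)(k_1)$ we keep only the region $q_1,q_2,q_3\geq k_1/4$. Its area is $k_1^2/32$, and $f_-\geq f_0/C$ on $[-K,K]$. Hence
\begin{equation}
\label{e:Tlow}
T\geq C^{-1}\e^{-2}e^{-\pi k_1/2}.
\end{equation}

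\medskip
\noindent\textit{Step 4: an upper bound for $T$.} Consider the set $|\re z|\geq K$, $|\im z|\leq\sqrt\e$, and remove from it the open rectangles $|\re z-k_j|<1$, $|\im z|<\sqrt\e$. On what remains, $1/|M|\leq C\sqrt\e$ by Lemma \ref{l:bounds} (ii). Inside the rectangles we estimate $f$ by the maximum principle. By \eqref{e:shifted} and \eqref{e:upper},
\[
T\leq C\sqrt\e\sup_{|k|\geq K}\cN(F)(k)\leq C\sqrt\e\Bigl(\sup_{|k|\geq K}\cN(f_+)(k)+C_3T\Bigr).
\]
We have $f_+(q)\leq C\omega(q)e^{-\pi|q|/2}$, with $\|\omega\|_1\leq C\e^{-1}|\log\e|$ and $\|\omega\|_\infty\leq C/\e$. Let $|k|\geq K$, so that $\sum|q_j|\geq K$ in the integral $\cN(f_+)(k)$. Where $|q_j|\leq k_1/2$ for some $j$, one of the factors $\omega$ is bounded, and the contribution is at most $C\|\omega\|_1^2e^{-\pi K/2}$. Elsewhere $\sum|q_j|\geq3k_1/2$, and the contribution is exponentially smaller. Therefore
\[
T\leq C\e^{-3/2}|\log\e|^2e^{-\pi k_1/2}.
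\]
For small $\e$ this contradicts \eqref{e:Tlow}.
\end{proof}

\section{Proof of the barrier inequalities}
\label{s:barriers}

This section contains the proof of Proposition \ref{p:barriers}.

\paragraph{A family of probability measures.} For $|k|\geq1$, let $\E_k$ denote the expectation with respect to the probability measure
\[
\frac{f_0(q_1)f_0(q_2)f_0(q_3)}{(1+k^2)f_0(k)}\di q_1\di q_2
\]
on the plane $q_1+q_2+q_3=k$. By symmetry, $\E_kq_j=k/3$. For $|k|\leq K$,
\[
\frac{\cN(f_\pm)(k)}{M(k)f_\pm(k)}=\E_kI_\pm,\qquad I_\pm:=\omega(q_1)\omega(q_2)\omega(-q_3)\,e^{\psi_\pm(q_1)+\psi_\pm(q_2)+\psi_\pm(-q_3)-\psi_\pm(k)}.
\]
So we must prove that
\begin{equation}
\label{e:goal}
\E_kI_+\leq1-C_1\e,\qquad \E_kI_-\geq1.
\end{equation}
Note that $0\leq I_\pm\leq C_B\e^{-3}$, where $C_B$ denotes a constant depending on $B$.

Set $X:=|q_1|+|q_2|+|q_3|-|k|\geq0$. The above density is at most $Ck^{-2}e^{-\pi X/2}$, and the set $\{X\leq x\}$ has area at most $C(|k|+x)^2$. Hence
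\begin{equation}
\label{e:expmom}
\E_ke^X\leq C.
\end{equation}
As $|k|\to\infty$, the density of $y:=q/k$ tends to $2$ in the interior of the simplex $\{y_j\geq0,\ \sum y_j=1\}$ and to $0$ outside the simplex. So $y$ converges in law to the uniform distribution on the simplex, whose expectation we denote by $\E$. By \eqref{e:expmom}, all moments converge. Set
\[
\Delta_1:=\sum_j\varphi(q_j)-\varphi(k)=X-\sum_j\sqrt{|q_j|}+\sqrt{|k|}+O(1),\qquad \Delta_2:=\sum_jq_j^2-k^2.
\]
Since $\E\sum\sqrt{y_j}=\frac85$ and $\E\sum y_j^2=\frac12$, there is $K_0$ such that
\begin{equation}
\label{e:gain}
\E_k\Delta_1\leq-1,\qquad \E_k\Delta_2\leq-k^2/3\qquad\mbox{for }|k|\geq K_0.
\end{equation}

It is enough to show that, if $B$ is large, \eqref{e:goal} eventually holds along every sequence $(\e,k)$ with $\e\to0$, $K_0\leq|k|\leq K$ and $\e k\to\xi\in[-\xi_1,\xi_1]$.

\paragraph{Case 1: $\xi=0$.} Set $t:=\e|k|\to0$. By \eqref{e:expmom}, the event $X>\e^{-1/4}$ contributes $o(\e)$ to all the expectations below. On its complement, $\e|q_j|\leq t+\e^{3/4}$. For $|q|\leq k_1/2$ we have $\log\omega(q)=\alpha\e q+O(\e+\e^2q^2)$. Therefore
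\[
\log I_\pm=Y\pm B(\e\Delta_1+\e^2\Delta_2)+O(\e+t^2),\qquad Y:=\tfrac{3\alpha}2\e(q_1+q_2-q_3)-\tfrac\alpha2\e k.
\]
Here $\E_kY=0$, which is the reason for the linear term in $\psi_\pm$. Moreover, $|Y|\leq C(t+\sqrt\e)$. Since $|\Delta_1|\leq C(X+\sqrt{|k|})$, the term containing $B$ is $o(t+\sqrt\e)$. Thus $I_\pm=1+\log I_\pm+O(\e+t^2)$, and eventually the implied constants do not depend on $B$. By \eqref{e:gain},
\[
\pm(\E_kI_\pm-1)\leq(C-B/3)(\e+t^2).
\]
This implies \eqref{e:goal} if $B\geq3(C+C_1)$.

\paragraph{Case 2: $\xi\neq0$.} Now $|k|\to\infty$. Set $\omega_0(s):=s^2/p(s)$. For $y$ in the open simplex,
\[
I_\pm\to H(\xi,y)\,e^{\mp B\xi^2(1-\sum y_j^2)},\qquad H(\xi,y):=\omega_0(\xi y_1)\,\omega_0(\xi y_2)\,\omega_0(-\xi y_3)\,e^{-\alpha\xi y_3}.
\]
We check that the product of $I_\pm$ with the density of $y$ is dominated. Since $I_\pm=0$ unless $|q_j|\leq K$ for all $j$, only a bounded set of $y$ matters. Where $X>k_1/4$, the product tends to zero uniformly. Where $X\leq k_1/4$, at most one $|q_j|$ exceeds $2k_1/3$, so at most one of the factors $\omega$ is unbounded, say the first one. Then
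\[
k_1-|q_1|\geq\max\{1,\,1+|q_2|+|q_3|-X\}\geq\frac{1+|q_2|+|q_3|}{1+X}.
\]
By Lemma \ref{l:bounds} (i), the product is at most a constant times $(1+X)e^{-\pi X/2}/(|y_2|+|y_3|)$. This tends to zero outside the simplex, and is bounded by a locally integrable function of $y$. Hence
\[
\E_kI_\pm\to\Gamma_\pm(\xi):=\E\Bigl[H(\xi,y)\,e^{\mp B\xi^2(1-\sum y_j^2)}\Bigr].
\]
It remains to show that, for large $B$,
\begin{equation}
\label{e:Gamma}
\Gamma_+(\xi)<1<\Gamma_-(\xi)\qquad\mbox{for }0<|\xi|\leq\xi_1.
\end{equation}
For small $\xi$ we have $H=1+\alpha\xi(y_1+y_2-2y_3)+O(\xi^2)$, and the linear term has mean zero. So $|\Gamma_\pm(\xi)-1\pm B\xi^2/2|\leq C\xi^2+C_B|\xi|^3$. Hence there are $B_0$ and $\xi_*>0$ such that \eqref{e:Gamma} holds for $B=B_0$ and $0<|\xi|\leq\xi_*$. By monotonicity, it holds in the same range for all $B\geq B_0$. For $\xi_*\leq|\xi|\leq\xi_1$ we have $1/C\leq H\leq C\sum_j(1-y_j)^{-1}$, and the upper bound is integrable on the simplex. Therefore $\Gamma_+\to0$ and $\Gamma_-\to\infty$ uniformly in this range as $B\to\infty$. This proves \eqref{e:Gamma} and Proposition \ref{p:barriers}.

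\section{Travelling waves as orbits of a reversible flow}
\label{s:flow}

From now on $v\in(v_1,2)$, so that $m=1$. We replace the nonlinearity by $N(U):=\min\{|U|^2,4\}\,U$, which agrees with $|U|^2U$ for $|U|\leq2$ and satisfies
\begin{equation}
\label{e:N}
|N(U)-N(V)|\leq C\min\{1,|U|^2+|V|^2\}\,|U-V|.
\end{equation}
To each of the three poles in \eqref{e:fractions} we assign one coordinate of $w=(a,b,\zeta)\in\C^3$. Set $\rho:=\re\lambda=1+O(\e)$ and
\begin{gather*}
\Lambda:=\mathrm{diag}(\lambda,-\bar\lambda,ik_1),\qquad g:=(\beta,-\bar\beta,i\sqrt\e\,r_1),\\
\ell(w):=a+b+\sqrt\e\,\zeta,\qquad S(a,b,\zeta):=(\bar b,\bar a,\bar\zeta).
\end{gather*}
Although $k_1$ is large, $\|e^{\Lambda x}\|=e^{\rho|x|}$.

\begin{prop}
\label{p:flow}
For small $\e>0$ there is a function $h:\C^3\to\C$, jointly continuous in $(\e,w)$, with the following properties.
\begin{enumerate}
\item[(i)] $h$ is $C$-Lipschitz, $|h(w)-\ell(w)|\leq C\e^2|w|$, $h(e^{i\vartheta}w)=e^{i\vartheta}h(w)$ and $h(Sw)=\overline{h(w)}$.
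\item[(ii)] If $w:\R\to\C^3$ solves
\begin{equation}
\label{e:ode}
w'=\Lambda w+N(h(w))\,g,
\end{equation}
then so do $e^{i\vartheta}w$ and $x\mapsto Sw(-x)$. Moreover, $U:=h(w)$ solves $M(D)U=N(U)$.
\item[(iii)] If in addition $w(x)\to0$ as $x\to-\infty$, then along the whole orbit
\begin{equation}
\label{e:flux}
\tfrac12|p'(\e k_1)|\,|\zeta|^2\leq\re(\mu a\bar b)+C|w|^4.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Consider the system
\begin{equation}
\label{e:system}
w'=\Lambda w+N(U)g,\qquad U=\ell(w)+R*N(U).
\end{equation}
Given $w(0)=w_0$, it is equivalent to the fixed point equation
\begin{equation}
\label{e:fixed}
U(x)=\ell(e^{\Lambda x}w_0)+\int_0^x\ell(e^{\Lambda(x-s)}g)N(U(s))\di s+(R*N(U))(x).
\end{equation}
On continuous functions with the norm $\sup_xe^{-\eta|x|}|U(x)|$, the right-hand side has Lipschitz constant at most $C/(\eta-\rho)+C\e^2$. We fix $\eta$ large, and then take $\e$ so small that this constant is less than $\frac12$ and $3\eta\leq\sigma/\e$. Then \eqref{e:fixed} has a unique solution. It is $C$-Lipschitz in $w_0$, continuous in $\e$ by Lemma \ref{l:fractions}, and zero for $w_0=0$. In particular, $|U(x)|\leq C|w_0|e^{\eta|x|}$. Set $h(w_0):=U(0)$.

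System \eqref{e:system} is invariant under translations, under rotations of the phase, and under $(w,U)\mapsto(Sw(-\cdot),U^*)$. Together with uniqueness and the bound on $R$, this gives (i), and shows that $U(x)=h(w(x))$ for all $x$. So $w$ solves \eqref{e:ode}. Since \eqref{e:ode} has a Lipschitz vector field, all its solutions arise in this way.

For each zero $z$ of $M$, the entire function $M_z(k):=M(k)/(k-z)$ is the Fourier transform of a compactly supported distribution, and $M(D)=M_z(D)(D-z)$. By \eqref{e:system}, each of the functions $a$, $b$, $\sqrt\e\,\zeta$ solves $(D-z)y=N(U)/M'(z)$, where $z=-i\lambda$, $i\bar\lambda$, $k_1$ respectively. Identity \eqref{e:fractions} says that $\sum_zM_z/M'(z)+M\hat R=1$. Hence $M(D)U=N(U)$ in the sense of distributions, and this equation shows that $U$ is of class $C^1$. This proves (ii).

Since $\overline UN(U)$ is real, we have $\im(\overline U\,M(D)U)=0$. This identity says that the mass flux
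\[
J[U]:=\frac1{\e\cos\kappa}\Bigl(\frac1\e\int_{x-\e}^x\im\bigl(e^{i\kappa}\overline{U(s)}U(s+\e)\bigr)\di s-\sin\kappa\,|U(x)|^2\Bigr)
\]
does not depend on $x$. Under the assumption of (iii), $J[U]=0$. By translation, it is enough to prove \eqref{e:flux} at $x=0$. Let $w_0=(a,b,\zeta)$ and $U_0(x):=\ell(e^{\Lambda x}w_0)$. By \eqref{e:N} and \eqref{e:fixed}, $|U-U_0|\leq C\e|w_0|^3$ on $[-\e,\e]$, so $|J[U]-J[U_0]|\leq C|w_0|^4$. Since $M(D)U_0=0$, the flux $J[U_0]$ is also independent of $x$. To compute it we may therefore discard all terms containing a non-constant exponential in $x$. The remaining terms give
\[
\begin{split}
J[U_0]&=\frac{2\re\bigl((\sin(\kappa-i\e\lambda)-\sin\kappa)a\bar b\bigr)+\e(\sin(\kappa+\e k_1)-\sin\kappa)|\zeta|^2}{\e\cos\kappa}\\
&=\re(\mu a\bar b)+\tfrac12p'(\e k_1)|\zeta|^2.
\end{split}
\]
As $p'(\e k_1)<0$, this proves (iii).
\end{proof}

In the limit $\e\to0$, the first two equations in \eqref{e:ode} become
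\[
a'=a-\tfrac12N(a+b),\qquad b'=-b+\tfrac12N(a+b).
\]
This is the equation $U''=U-N(U)$ in the variables $U=a+b$, $U'=a-b$. The soliton corresponds to
\[
w^0=(a^0,b^0,0):=\tfrac12(Q+Q',\,Q-Q',\,0).
\]

\begin{lem}
\label{l:unstable}
For small $\e>0$, equation \eqref{e:ode} has a solution $w=(a,b,\zeta)$, depending continuously on $\e$, such that $|w(x)|\leq Ce^{\rho x}$ for $x\leq0$, $a(0)=\overline{b(0)}$, and $w\to w^0$ locally uniformly as $\e\to0$.
\end{lem}

\begin{proof}
We may assume $\frac34\leq\rho\leq\frac54$. On $(-\infty,-x_1]$ consider the equation
\[
w(x)=\bigl(2\sqrt2\,e^{\lambda x},0,0\bigr)+\int_{-\infty}^xN(h(w(s)))\,e^{\Lambda(x-s)}g\di s
\]
in the ball of radius $3$ for the norm $\sup_xe^{-3x/4}|w(x)|$. By \eqref{e:N}, the integral is $O(e^{9x/4})$, and we get a contraction if $x_1$ is large, uniformly in $\e$. Its fixed point is $O(e^{\rho x})$ and extends to a global solution of \eqref{e:ode}. By dominated convergence, the Picard iterates are continuous in $\e$. As $\e\to0$, their third components are $O(\sqrt\e)$ and the other two converge to the iterates for the limit system, whose fixed point is $w^0$. So $w(-x_1)$ is continuous in $\e$ and tends to $w^0(-x_1)$.

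Since $|(e^{-ik_1x}\zeta)'|\leq C\sqrt\e\,|w|$, Gronwall's inequality shows that $\zeta\to0$ locally uniformly and that $(a,b)\to(a^0,b^0)$ locally in $C^1$. The function $|a^0|^2-|b^0|^2=QQ'$ has a simple zero at $0$, and $a^0(0)=b^0(0)>0$. Hence $|a|=|b|$ at a unique point near $0$, which is continuous in $\e$ and tends to $0$. We translate this point to $0$, and multiply $w$ by $e^{-i\vartheta}$, where $2\vartheta:=\arg(a(0)b(0))\to0$.
\end{proof}

\section{Existence of waves with two humps}
\label{s:two}

We now prove Theorem \ref{t:A}. Let $w$ be the orbit of Lemma \ref{l:unstable} and $U:=h(w)$. We follow it until $|a|$ and $|b|$ agree again.

\begin{lem}
\label{l:return}
For small $\e$ there is a finite number $L>0$, which is continuous in $\e$ and tends to $+\infty$ as $\e\to0$, such that
\[
|w(x)|\leq Ce^{-\rho|x|}\quad\forall x\leq L,\qquad |a(L)|=|b(L)|\geq C^{-1}e^{-\rho L},\qquad \re\bigl(b(L)e^{-iL\im\lambda}\bigr)>0.
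\]
\end{lem}

\begin{proof}
By \eqref{e:flux}, there are $r_0>0$ and $C_4\geq1$, independent of $\e$, such that along our orbit the conditions $|w|\leq r_0$ and $|a|\leq|b|$ imply $|w|\leq C_4|b|$. They then also imply
\begin{equation}
\label{e:b}
|a'-\lambda a|+|b'+\bar\lambda b|\leq C|b|^3.
\end{equation}
We have $|a^0|<b^0$ on $(0,+\infty)$. Fix a large $x_0$ with $C_4|w^0(x_0)|<r_0$. For small $\e$ we have $|a(x_0)|<|b(x_0)|$ and $C_4|w(x_0)|<r_0$. Let $L\in(x_0,+\infty]$ be the first point after $x_0$ at which $|a|=|b|$. By Lemma \ref{l:unstable}, $L\to+\infty$ as $\e\to0$.

If $x_0$ is large enough, \eqref{e:b} shows that $|b|$ decays at rate at least $\frac12$ on $[x_0,L)$, as long as $|w|\leq r_0$. Then $|w|\leq C_4|b(x_0)|<r_0$, so this condition persists up to $L$. Integrating \eqref{e:b}, we find that up to $L$
\[
b(x)=b(x_0)\,e^{-\bar\lambda(x-x_0)+\theta(x)},\qquad |\theta(x)|\leq C|b(x_0)|^2\leq\tfrac1{10}.
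\]
Since $b(x_0)\to b^0(x_0)>0$ and $\im\lambda\to0$, this gives the three stated estimates, the last two provided that $L$ is finite.

Suppose that $L=+\infty$ along a sequence $\e\to0$. Then $|U(x)|\leq Ce^{-|x|/2}$ on $\R$ and $U\to Q$ locally uniformly, so $U\to Q$ in $L^2\cap L^\infty$. In particular $|U|<2$, and $U$ solves \eqref{e:main}. This contradicts Theorem \ref{t:B}. Hence $L$ is finite for all small $\e$. At $x=L$, the derivative of $|a|^2-|b|^2$ is $4\rho|b|^2+O(|b|^4)>0$ by \eqref{e:b}. So $L$ is continuous in $\e$.
\end{proof}

The radiation $\zeta(L)$ is very small, and we have no formula for its size. Reversibility nevertheless determines its phase.

\begin{lem}
\label{l:phase}
The purely imaginary number $A:=2i\im\zeta(0)$ is not zero, and
\[
\zeta(L)=A\,e^{ik_1L}\,(1+o(1))\qquad\mbox{as }\e\to0.
\]
\end{lem}

\begin{proof}
We compare $w$ with the reflected orbit $\tilde w(x)=(\tilde a,\tilde b,\tilde\zeta)(x):=Sw(-x)$, which is $O(e^{-\rho x})$ for $x\geq0$. Integrating the first and third equations in \eqref{e:ode} from $+\infty$, we get
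\begin{equation}
\label{e:slaved}
|\tilde a(x)|+|\tilde\zeta(x)|\leq Ce^{-3\rho x}\qquad\forall x\geq0.
\end{equation}
Since $a(0)=\overline{b(0)}$, the difference $d:=w-\tilde w$ satisfies $d(0)=(0,0,A)$. By \eqref{e:N} and Lemma \ref{l:return}, on $[0,L]$ we have
\[
d'=\Lambda d+\nu(x)g,\qquad |\nu(x)|\leq Ce^{-2\rho x}|d(x)|.
\]
Gronwall's inequality gives $|d(x)|\leq C|A|e^{\rho x}$, so $|\nu(x)|\leq C|A|e^{-\rho x}$. The third component of $g$ is $O(\sqrt\e)$, and hence
\begin{equation}
\label{e:dzeta}
\bigl|\zeta(L)-\tilde\zeta(L)-Ae^{ik_1L}\bigr|\leq C\sqrt\e\,|A|.
\end{equation}
On the other hand, Lemma \ref{l:return} and \eqref{e:slaved} give
\[
C|A|e^{\rho L}\geq|a(L)|-|\tilde a(L)|\geq C^{-1}e^{-\rho L}.
\]
So $|A|\geq C^{-1}e^{-2\rho L}>0$. By \eqref{e:slaved}, $|\tilde\zeta(L)|\leq Ce^{-\rho L}|A|=o(|A|)$, and the claim follows from \eqref{e:dzeta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
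In the next formula, $a$, $b$ and $\zeta$ are evaluated at $L$. Consider
\[
Z(\e):=\zeta^2\bar a\bar b=\frac{e^{2i(k_1-\im\lambda)L}}{|b|^2}\cdot\bigl(\zeta^2e^{-2ik_1L}\bigr)\cdot\bigl(\bar b\,e^{iL\im\lambda}\bigr)^2\cdot\bigl(\bar ab\bigr).
\]
The three expressions in brackets are continuous and non-zero for small $\e$, and each of them avoids a fixed ray. Indeed, the first one has negative real part by Lemma \ref{l:phase}. The second one has positive real part by Lemma \ref{l:return}. For the third one, \eqref{e:flux}, Lemma \ref{l:return} and $\mu\to-2i$ give $\im(a\bar b)\geq-o(1)|ab|$, so $\bar ab$ avoids the positive imaginary axis. Therefore $Z$ has a continuous argument of the form
\[
2(k_1-\im\lambda)L+O(1),
\]
which tends to $+\infty$ as $\e\to0$. By the intermediate value theorem, $Z(\e_j)$ is real and positive along a sequence $\e_j\to0$.

Let $\e=\e_j$ and $\vartheta:=\arg\zeta(L)$. Then $e^{-i\vartheta}\zeta(L)$ is real, while $e^{-i\vartheta}a(L)$ and $e^{-i\vartheta}b(L)$ have the same modulus and a positive product. So $e^{-i\vartheta}w(L)$ is a fixed point of $S$. The solutions $w$ and $x\mapsto e^{2i\vartheta}Sw(2L-x)$ of \eqref{e:ode} agree at $L$, and hence everywhere. By Proposition \ref{p:flow} (i),
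\begin{equation}
\label{e:sym}
U(x)=e^{2i\vartheta}\,\overline{U(2L-x)}\qquad\forall x\in\R.
\end{equation}
On $(-\infty,L]$ we have $|U(x)|\leq Ce^{-|x|/2}$ by Lemma \ref{l:return}. Since $U\to Q$ locally uniformly, it follows that $\sup_{x\leq L}|U-Q|\to0$. Together with \eqref{e:sym}, this gives both estimates of Theorem \ref{t:A}, with $L_j:=L$ and $\vartheta_j:=2\vartheta$. In particular, $|U|<2$ on $\R$ for large $j$. So $N(U)=|U|^2U$, and $U$ solves \eqref{e:main}. The waves \eqref{e:ansatz} have velocity $v$ and non-zero amplitudes tending to zero, so there are infinitely many of them, even up to the symmetries of \eqref{e:dnls}.
\end{proof}

\end{document}
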